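# The Gaiotto–Witten correspondence with knots, for every semisimple group and every twisting parameter

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the solutions of the twisted extended Bogomolny equations on $\Sigma\times(0,\infty)$ with a Nahm pole and knot singularities. For every compact Riemann surface, every semisimple gauge group and every real twisting parameter $\lambda$, they correspond bijectively to semistable $\lambda$-opers with apparent singularities. With knots, this was known for $SU(N)$, $\lambda=0$ and stable data. We also construct all the model knot solutions, and show that a weak boundary condition forces a solution to approach exactly one of them at each knot.

## 1. Introduction

### 1.1 Previous results

The extended Bogomolny equations are a three-dimensional reduction of the Kapustin–Witten equations. They depend on a real parameter $\lambda=\tan\beta$. Gaiotto and Witten [GW] predicted that their solutions with a Nahm pole and knots are classified by holomorphic data. For $\lambda\ne0$, the case used in their approach to the Jones polynomial, these data are opers with singularities of trivial monodromy. To my knowledge, the best previous results for compact $\Sigma$ are the following.

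* **$\lambda=0$, with knots.** He and Mazzeo proved the correspondence for $SU(N)$ and stable Higgs bundles [HM2, Theorem 1.1], extending [HM1].
* **$\lambda\neq0$, without knots.** They proved it for $SU(N)$ in genus at least two [HM3]. That paper explicitly leaves the case of knots open.
* **Local models.** For $\lambda=0$, Witten [W] found the $SU(2)$ knot models, and Mikhaylov [Mi] treated higher rank through Toda systems. For $\lambda\ne0$, Dimakis [Di1] constructed the $SU(2)$ models for Kapustin–Witten parameter $t\in(0,\infty)$, that is, $|\beta|<\pi/6$.

The spaces of holomorphic data are studied further in [Di2, DDX].

### 1.2 The equations

Let $G$ be a connected complex semisimple group. Embed it in $SL_N(\mathbb C)$ so that it is closed under the conjugate transpose $*$, and put $K=G\cap SU(N)$. Fix a $*$-stable maximal torus $T$ and a Borel subgroup $B=TU$. Let $U_-$ be the opposite unipotent group, $Z$ the centre, and $\alpha_j$ the simple roots. Fix a principal $\mathfrak{sl}_2$-triple
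$$f=\sum_j f_j,\quad f_j\in\mathfrak g_{-\alpha_j},\qquad e=f^*,\qquad h=[e,f],\quad \alpha_j(h)=2 .$$

Let $\Sigma$ be a compact connected Riemann surface with metric $\varrho^2|dz|^2$. Give $\Sigma\times(0,\infty)_y$ the product metric. Fix $\lambda\in\mathbb R$ and put
$$\kappa=\tfrac12\varrho\sqrt{1+\lambda^2},\qquad (w_1,w_2,w_3)=(\kappa^{-2},\kappa^{-2},1),\qquad(\partial_1,\partial_2,\partial_3)=(\partial_{\bar z},\lambda\partial_z,\partial_y).$$
The Laplacian is $\Delta=\sum w_i\partial_i\bar\partial_i$, where $\bar\partial_i$ is the conjugate vector field.

The fields are a connection $\nabla$ on a $K$-bundle, an adjoint-valued $(1,0)$-form $\theta\,dz$, and a Hermitian adjoint-valued function $\chi$. Set
$$D_1=\nabla_{\bar z}+\lambda\theta^*,\qquad D_2=\lambda\nabla_z+\theta,\qquad D_3=\nabla_y+\chi .$$
In a unitary frame write $D_i=\partial_i+a_i$ and $D_i^\dagger=-\bar\partial_i+a_i^*$. The triple $a=(a_1,a_2,a_3)$ is an arbitrary $\mathfrak g$-valued triple, and it determines the fields. The equations are
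$$[D_i,D_j]=0,\qquad \Omega:=\sum_i w_i[D_i,D_i^\dagger]=\sum_i w_i\big(\partial_ia_i^*+\bar\partial_ia_i+[a_i,a_i^*]\big)=0. \tag{1}$$
These are the equations of [GW, HM3], with $\theta=\phi_z$, $\chi=-i\phi_1/\cos\beta$, and their second operator multiplied by $\lambda$. Differences of normalisation amount to a constant rescaling of the metric of $\Sigma$.

The Nahm pole, called "tilted" when $\lambda\neq0$, is
$$a^{\rm NP}=\big(0,\ \kappa f/y,\ -h/(2y)\big).$$

Fix a finite set $S\subset\Sigma$ and a finite atlas of relatively compact charts. We take each $p\in S$ to be the centre of a chart with $\varrho(p)=1$. Let $r:\Sigma\to[0,1]$ be smooth and positive off $S$, and equal to $|z|$ near each $p\in S$. A smooth solution of (1) is **admissible** if, for some positive constants $C,m,\epsilon,y_1$, it satisfies the following conditions.

* **(B1)** Each point of $\Sigma\setminus S$ has a neighbourhood $V$ and a unitary frame on $V\times(0,y_1]$ in which $|a-a^{\rm NP}|\le Cr^{-m}y^{\epsilon-1}$.
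* **(B2)** $|\chi|\le C/y$ for $y\le1$.
* **(B3)** $\sup_\Sigma|\chi|\to0$ as $y\to\infty$.

Condition (B1) does not depend on the chart, because a change of coordinate is compensated by a $y$-independent $T\cap K$-valued gauge transformation. No model is prescribed at $S$, and no limiting connection is prescribed at infinity.

### 1.3 Holomorphic data

A **$\lambda$-oper with singularities in $S$** is a triple $(P,D,P_B)$. Here $P$ is a holomorphic $G$-bundle on $\Sigma$, $D$ is a holomorphic $\lambda$-connection, locally $\lambda\partial_z+\Phi(z)$, and $P_B$ is a holomorphic $B$-reduction. In frames of $P_B$ we require
$$\Phi\equiv\sum_j\varphi_jf_j \pmod{\mathfrak b},\qquad \varphi_j\text{ has no zeros outside }S.$$
The **charge** at $p$ is $k(p)=(\operatorname{ord}_p\varphi_j)_j$.

Let $E=P\times_G\mathbb C^N$. The oper is **semistable** if every $D$-invariant holomorphic subbundle of $E$ has degree at most zero. This is automatic for $\lambda\ne0$. For semistable $E$, let $\operatorname{Gr}E$ be the sum of its Jordan–Hölder factors.

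For $G=SL_N$ the flag is generated under $D$ by its line $L$. So for $\lambda=0$ these opers are the triples $(\mathcal E,\varphi,L)$ of [HM2], without the stability requirement.

We use one deep external result, the non-abelian Hodge theorem of Hitchin, Donaldson, Corlette and Simpson. For arbitrary $\lambda$ see [Mo, Theorem 1.1].

> A degree-zero vector bundle with $\lambda$-connection on $\Sigma$ has a *harmonic metric*, that is, a $y$-independent solution of $\Omega=0$, if and only if it is polystable. This metric is unique up to automorphism.

The fields of a harmonic metric solve Hitchin's equations, so $\nabla+\theta\,dz+\theta^*d\bar z$ is flat.

### 1.4 Results

For every tuple $k=(k_j)$ of nonnegative integers, Proposition 7 constructs a model solution $a^k$ on $\mathbb C\times(0,\infty)$, homogeneous of degree $-1$. A solution has a **knot of charge $k$** at $p$ if, in some unitary frame near $(p,0)$ and for some $\epsilon>0$,
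$$a=(a_1^k,\ \varrho\,a_2^k,\ a_3^k)+O(y^{\epsilon-1}). \tag{2}$$
This is the usual knot condition. The factor $\varrho$ is the one already present in $a^{\rm NP}$. We check in §4 that (2) implies (B1) and (B2) near $p$.

**Main Theorem.** *Let $G$, $\lambda$, $\Sigma$ and $S$ be arbitrary.*

**(a)** *Gauge equivalence classes of admissible solutions are in natural bijection with isomorphism classes of semistable $\lambda$-opers with singularities in $S$.*

**(b)** *At each $p\in S$, an admissible solution has a knot of exactly one charge, namely the charge $k(p)$ of its oper. Moreover, (2) holds for every $\epsilon<1$.*

**(c)** *As $y\to\infty$, the solution converges smoothly, modulo unitary gauge transformations of $E$, to the harmonic bundle $\operatorname{Gr}E$. If $E$ is polystable, the metric itself converges to a harmonic $K$-reduction of $P$.*

The theorem of [HM2] is the case $G=SL_N$, $\lambda=0$, $E$ stable. The bijection of [HM3] is the case $G=SL_N$, $\lambda\ne0$, $S=\emptyset$, genus at least two. The following points are new.

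1. Knots are allowed for $\lambda\ne0$. This is new even for $SU(2)$.
2. The group is arbitrary, both in the correspondence and in the twisted models.
3. Reducible limits are allowed, and semistability is shown to be necessary and sufficient.
4. The knot asymptotics and the convergence at infinity are deduced from (B1)–(B3).

In §7 we count the solutions on $S^2\times(0,\infty)$ for $G=SL_N$ and $\lambda\neq0$.

The comparison of metrics and the Dirichlet problem in §2 adapt ideas of Donaldson [Do] and Simpson [Si]. Exhaustion with a scalar barrier is in the spirit of Ni and Ren [NR]. Recovering the flag from growth rates is due to [GW]. The key observation here is that a crude scale-invariant approximation near a knot is enough. With $R=(|z|^2+y^2)^{1/2}$, its error is $O(1/(yR))$, and the bounded barrier $(y/R)^\nu$ absorbs this error.

## 2. The equation for the metric

For a solution of (1), parallel transport by $D_3$ identifies the complexified bundle with the pull-back of a pair $(P,D)$ on $\Sigma$. In holomorphic frames,
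$$D_1=\partial_{\bar z},\qquad D_2=\lambda\partial_z+\Phi(z),\qquad D_3=\partial_y .$$
The $K$-structure becomes a family $H(y)$ of **$G$-metrics** on $E$, meaning that locally $H=g^*g$ with $g\in G$. Conversely, such a family gives fields by passing to a unitary frame, where the operators are $gD_ig^{-1}$. It remains to solve $\Omega(H)=0$.

From now on, metrics on $E$ have determinant one. They need not be $G$-metrics unless we say so. For $q=H^{-1}H'$ let
$$d(H,H')=\log\frac{\text{largest eigenvalue of }q}{\text{smallest eigenvalue of }q}.$$
This is a distance function, and $|\log q|\le d\le2|\log q|$ in the operator norm. In a holomorphic frame $\chi=-\frac12H^{-1}\partial_yH$. Hence the $d$-speed of the curve $y\mapsto H(z,y)$ lies between $2|\chi|$ and $4|\chi|$.

In Lemmas 1–3 the operators $D_i=\partial_i+a_i$ need not commute.

**Lemma 1.** *Put $q=H^{-1}H'$ and $q_i=[D_i,q]$, and take adjoints with respect to $H$.*

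1. *In the sense of distributions, $\Delta d(H,H')\ge-2|\Omega(H)|_H-2|\Omega(H')|_{H'}$.*
2. *If $\Omega(H)=\Omega(H')=0$, then $\Delta\operatorname{tr}q=\sum w_i\operatorname{tr}(q_iq^{-1}q_i^*)$.*
3. *If $\Omega(H)=0$ and $v$ is a nowhere zero section with all $D_iv=0$, then $|v|^2$ and $\log|v|^2$ are subharmonic.*

*Proof.* The $H'$-adjoint of $D_i$ is $q^{-1}D_i^\dagger q=D_i^\dagger-q^{-1}q_i^*$. Therefore
$$\Omega(H')-\Omega(H)=-\sum w_i[D_i,q^{-1}q_i^*]. \tag{3}$$
Multiply by $q^n$ and take the trace. With $\tau=\operatorname{tr}q^n$, this gives
$$\tfrac1n\Delta\tau=Q-\operatorname{tr}\big(q^n(\Omega(H')-\Omega(H))\big),\qquad Q=\sum_iw_i\sum_{l=0}^{n-1}\operatorname{tr}(q^lq_iq^{n-2-l}q_i^*).$$
The case $n=1$ is assertion 2.

Diagonalise $q$, with eigenvalues $x_b$. All terms of $Q$ are nonnegative. Keeping the diagonal terms and applying Cauchy–Schwarz gives
$$Q\ge n\sum_{i,b}w_ix_b^{n-2}|(q_i)_{bb}|^2\ge\frac{|\operatorname{grad}\tau|^2}{n\tau}.$$
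Since $q$ is positive for both metrics, it follows that $\Delta(\frac1n\log\tau)\ge-|\Omega(H)|_H-|\Omega(H')|_{H'}$. Add the inequality with $H$ and $H'$ exchanged, and let $n\to\infty$. This proves assertion 1.

For assertion 3, direct differentiation gives $\Delta|v|^2=\sum w_i|D_i^\dagger v|^2$ and $\big|\operatorname{grad}|v|^2\big|^2=\sum w_i|\langle D_i^\dagger v,v\rangle|^2$. Now apply Cauchy–Schwarz. ∎

We use three standard facts about a continuous subharmonic function $F$.

* On a cylinder $\Sigma\times I$, the function $y\mapsto\int_\Sigma F$ is convex.
* On $\Sigma\times[Y,\infty)$, if $F\le o(y)$, then $F\le\max_{y=Y}F$. We call this the *half-cylinder principle*.
* On a Euclidean half-space, if $F$ is bounded and has boundary values $\le0$ outside a finite set, then $F\le0$ (Phragmén–Lindelöf).

**Lemma 2.** *On the unit ball, suppose that $\varrho^{\pm1}$ and the $a_i$ have given bounds in every $C^l$. If $\Omega(H)=0$ and $d(H,1)\le C$, then $H$ is uniformly bounded in every $C^l$ on smaller balls. The same holds up to a smooth boundary portion on which $H=1$.*

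*Proof.* The equation has the form $\Delta H=F(x,H,\partial H)$ with $|F|\le C(1+|\partial H|^2)$. By elliptic regularity it suffices to bound $\partial H$.

Suppose there is no such bound. After shrinking the ball slightly, take a violating sequence. Rescale it about maximum points of $(1-|x|)|\partial H|$, so that the gradient has norm one at the new origin. The rescaled gradients are at most $2$ on balls whose radii tend to infinity.

By $W^{2,p}$ estimates, a subsequence converges in $C^1_{\rm loc}$. The limit is a bounded nonconstant solution $H$ with $a_i=0$ and $\varrho$ constant. It is defined either on $\mathbb R^3$, or on a half-space with boundary value $1$. By Lemma 1, $v^*Hv$ is subharmonic for each constant vector $v$.

On a half-space this gives $H\le1$. Since $\det H=1$, we get $H=1$, a contradiction.

On $\mathbb R^3$, the averages of a bounded subharmonic function over large balls tend to its supremum. So the averages of $H$ tend to a matrix $H_*$ with $H\le H_*$ everywhere. The nonnegative function $\operatorname{tr}(H_*-H)$ has infimum zero, so $\det H_*=1$. Thus $H=H_*$, again a contradiction. ∎

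**Lemma 3.** *Let $\bar H$ be a smooth $G$-metric on $\Sigma\times(0,\infty)$ or $\mathbb C\times(0,\infty)$. On any compact smooth domain there is a $G$-metric $H$ with $\Omega(H)=0$ and boundary value $\bar H$.*

*Proof.* Let $\nabla$ be the connection determined by $\bar H$. By integrating in $y$, choose a Hermitian adjoint-valued section $b$ with $2\nabla_yb=\Omega(\bar H)$. Replace $D_3$ by $D_3-(1-t)b$, and call the resulting expression $\Omega_t$. Since $[D_3,D_3^\dagger]=2\nabla_y\chi$, we have $\Omega_t(\bar H)=t\,\Omega(\bar H)$. So the Dirichlet problem is solvable at $t=0$. We show that the set of $t\in[0,1]$ where it is solvable is open and closed.

At a solution $H$, consider the map $s\mapsto e^{s/2}\Omega_t(He^s)e^{-s/2}$. It sends Hermitian adjoint-valued $C^{2,\alpha}$ sections with zero boundary value to Hermitian adjoint-valued $C^{\alpha}$ sections. By (3), its derivative $L$ at zero has principal part $-\Delta$, and
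$$\operatorname{tr}(sLs)=-\tfrac12\Delta\operatorname{tr}s^2+\sum w_i\operatorname{tr}\big([D_i,s][D_i,s]^*\big).$$
The maximum principle shows that $L$ is injective. It has index zero, so it is invertible. This gives openness.

Lemma 1 and the maximum principle bound $d(H,\bar H)$ independently of $t$. Lemma 2, applied in $\bar H$-unitary frames, then gives closedness. ∎

## 3. From solutions to opers

**Proposition 4.** *An admissible solution canonically determines a semistable $\lambda$-oper with singularities in $S$.*

*Proof.* We already have $(P,D)$. We may assume $\epsilon<1$. Fix $z_0\notin S$ and a neighbourhood $V$ as in (B1), on which $r$ varies by at most a factor of two. Let $\Psi\in G$ convert coordinates in a holomorphic frame to coordinates in the unitary frame of (B1). Then $H=\Psi^*\Psi$ and
$$a_1=-\Psi_{\bar z}\Psi^{-1},\qquad a_2=-\lambda\Psi_z\Psi^{-1}+\Psi\Phi\Psi^{-1},\qquad a_3=-\Psi_y\Psi^{-1}. \tag{4}$$

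*Step 1: asymptotics in $y$.* We use Levinson's method. Write $a_3=-h/(2y)+\eta$ and $\gamma(x)=(e^x-1)/x$. The equation $D_3(e^\xi y^{h/2})=0$ is equivalent to
$$\xi_y-\frac{[h,\xi]}{2y}=F(\xi):=-\gamma(\operatorname{ad}\xi)^{-1}\eta .$$
Let a subscript $n\in\mathbb Z$ denote the component on which $\operatorname{ad}h=2n$. Consider the integral equations
$$\xi_n=y^n\int_0^yt^{-n}F(\xi)_n\,dt\quad(n\le0),\qquad \xi_n=-y^n\int_y^{y_0}t^{-n}F(\xi)_n\,dt\quad(n\ge1).$$
On a small ball in the space of bounded continuous functions on $V\times(0,y_0]$, the right side is bounded by $Cr^{-m}y^\epsilon$. Its Lipschitz constant is at most $Cr^{-m}y_0^\epsilon$. It is therefore a contraction for $y_0=r(z_0)^{m/\epsilon}/C_1$, with $C_1$ large and independent of $z_0$. Putting $g=e^\xi$, we obtain for $y\le y_0$
$$\Psi=g\,y^{h/2}c(z),\qquad |g-1|\le Cr^{-m}y^\epsilon\le\tfrac12, \tag{5}$$
with $c:V\to G$ continuous.

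Use holomorphic frames from a fixed finite family covering all of $\Sigma$. Then (B2) gives $|\Psi^{\pm1}|\le Cy^{-C}$. Evaluating (5) at $y_0$ shows that
$$|c^{\pm1}|\le Cr^{-m'}, \tag{6}$$
with constants independent of $z_0$.

By (5), an element $X\in\mathfrak g$ has bounded $H$-norm as $y\to0$ exactly when $\operatorname{Ad}(c)X\in\mathfrak b$. This intrinsic condition defines a continuous $B$-reduction $P_B$ on $\Sigma\setminus S$. Its frames are those in which $c\in B$.

*Step 2: the oper condition.* Change the holomorphic frame by a constant so that $c(z_0)=1$, and shrink $V$. Write elements of the open cell $BU_-$ as $x=x_+x_-$. We have $g_\pm=1+O(y^\epsilon)$, and $\tilde c=y^{-h/2}g_-y^{h/2}c$ tends uniformly to $c$. Hence, for small $y$,
$$\Psi_+=g_+y^{h/2}\tilde c_+,\qquad \Psi_-=\tilde c_-\longrightarrow c_- .$$
The factors $\Psi_\pm$ are smooth because $\Psi$ is smooth.

On $\mathfrak g/\mathfrak b$ the operator $\operatorname{Ad}(y^{-h/2})$ has norm $O(y)$, and it sends $f/y$ to $f$. Apply $\operatorname{Ad}(\Psi_+^{-1})$ to (4) and use (B1). Modulo $\mathfrak b$, and uniformly as $y\to0$,
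$$(\partial_{\bar z}\Psi_-)\Psi_-^{-1}\to0,\qquad -\lambda(\partial_z\Psi_-)\Psi_-^{-1}+\operatorname{Ad}(\Psi_-)\Phi\to\kappa\operatorname{Ad}(c_+^{-1})f. \tag{7}$$
The first limit shows that $c_-$ is holomorphic. So $P_B$ is holomorphic.

Now use any holomorphic frame of $P_B$, so that $c_-=1$. By (7), $\lambda\partial_z\Psi_-$ converges uniformly. Its limit is zero because $\Psi_-\to1$. Thus $\Phi\equiv\kappa\operatorname{Ad}(c^{-1})f$ modulo $\mathfrak b$. If $t$ is the $T$-component of $c$, this says
$$\Phi\equiv\sum\varphi_jf_j,\qquad\varphi_j=\kappa\,t^{\alpha_j}\neq0. \tag{8}$$

*Step 3: extension across $p\in S$.* Let $v_0$ be a highest weight vector of the irreducible representation whose highest weight is the sum of the positive roots. It is fixed by $ZU$. The orbit of its line is a closed projective embedding of $G/B$.

On a punctured disc about $p$ there are local holomorphic frames of $P_B$ with all $\varphi_j=1$. Any two differ by a $ZU$-valued map. So the vector $v_0$, taken in these frames, defines a single-valued holomorphic section on the punctured disc.

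By (8), in a fixed holomorphic frame on the full disc this section is $c^{-1}v_0$ times a power of $\kappa$. By (6) it is meromorphic at $p$. Its line therefore extends holomorphically, and so does $P_B$. The congruence $\Phi\equiv\sum\varphi_jf_j$ extends by continuity.

*Step 4: semistability.* Only $\lambda=0$ needs an argument. Let $W\subset E$ be invariant. Let $v$ be a local holomorphic generator of $\det W$, viewed in an exterior power of $E$. Then $D_2v$ is a scalar multiple of $v$, and subtracting that scalar from $D_2$ does not change $\Omega$. So $\log|v|^2$ is subharmonic by Lemma 1. Integrating over $\Sigma$ gives
$$M''(y)\ge4\pi\deg W,\qquad M(y)=\int_\Sigma\log\frac{|v|^2_{H(y)}}{|v|^2_{H(1)}} .$$
By (B3), $M'$ is bounded at infinity. Hence $\deg W\le0$. ∎

**Proposition 5.** *Admissible solutions with isomorphic opers are gauge equivalent.*

*Proof.* Identify the opers. We obtain two $G$-metrics $H,H'$ on the same bundle, and we use (5) for both, with common constants. By (8), $c'c^{-1}\in ZU$. Therefore
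$$\Psi'\Psi^{-1}=g'\,\big(y^{h/2}c'c^{-1}y^{-h/2}\big)\,g^{-1}$$
tends to an element of $Z\subset K$. So $d(H,H')\to0$ as $y\to0$, at each point outside $S$.

For $y\le1$, conjugation by $y^{h/2}$ does not increase the Hilbert–Schmidt norm on $B$. Thus (6) gives $d(H,H')\le C(1+|\log r|)$ for $y\le y_0$. For $y_0\le y\le1$ the same bound follows from (B2).

By dominated convergence, $\int_\Sigma d(H,H')\to0$ as $y\to0$. This function of $y$ is nonnegative. It is convex by Lemma 1, and it is $o(y)$ at infinity by (B3). So it vanishes, and $H=H'$. ∎

## 4. The model solutions

Write $F=O^*(\phi)$ if $|y^{|I|}\partial^IF|\le C_I\phi$ for every multi-index $I$. Put $R=(r^2+y^2)^{1/2}$. In this section $r=|z|$.

Given $k$, define $\mu\in\operatorname{Lie}T$ by $\alpha_j(\mu)=k_j$, and set
$$u=\tfrac h2\log y+\mu\log R,\qquad \hat f=\sum_j(z/R)^{k_j}f_j. \tag{9}$$

**Lemma 6.** *Suppose that in some frame*
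$$D_1=\partial_{\bar z}+b_1,\qquad D_2=\lambda\partial_z+\kappa\sum z^{k_j}f_j+b_2,\qquad D_3=\partial_y, \tag{10}$$
*with $b_1,b_2$ smooth $\mathfrak b$-valued functions of $z$. Let $H_0=e^{2u}$, and pass to a unitary frame by $e^u$. Near the origin,*
$$a=\big(0,\ \kappa\hat f/y,\ -h/(2y)\big)+O^*(1/R),\qquad|\Omega(H_0)|\le \frac{C}{yR}.$$
*If $b_1=b_2=0$ and $\kappa$ is constant, these estimates hold on the whole half-space.*

*Proof.* We have
$$a_1=-u_{\bar z}+\operatorname{Ad}(e^u)b_1,\qquad a_2=-\lambda u_z+\kappa\hat f/y+\operatorname{Ad}(e^u)b_2,\qquad a_3=-u_y.$$
Since $e^{\alpha_j(u)}=yR^{k_j}$, the terms containing $b_i$ are $O^*(1)$. This proves the first estimate.

Insert it into (1). The first derivatives of $\kappa\hat f$ are $O(1/R)$, so
$$\Omega(H_0)=y^{-2}\big([\hat f,\hat f^*]+h\big)+O(1/(yR)).$$
Finally, $[\hat f,\hat f^*]=\sum(r/R)^{2k_j}[f_j,f_j^*]=-h+O(y^2/R^2)$. ∎

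For $0<\nu<1$, the Euclidean Laplacian satisfies
$$-\Delta(y/R)^\nu=\nu(1-\nu)y^{\nu-2}R^{-\nu}+\nu(1+\nu)y^\nu R^{-\nu-2}\ \ge\ \frac{\nu(1-\nu)}{yR}. \tag{11}$$

We shall also use the following **rescaling remark**. Suppose the coefficients of $H_0=e^{2u}$ are $O^*(1/y)$. Let $H=e^u\sigma^2e^u$, with $\sigma$ positive Hermitian, be a solution at bounded distance from $H_0$. Rescale balls of radius $y/2$ to unit size and apply Lemma 2. This gives $\sigma=O^*(1)$.

Next, let $\phi$ be $y$ or $y/R$. Suppose an $O^*(1)$ function is $O(\phi^\nu)$ for all $\nu<1$. Interpolation between $C^0$ and high $C^l$ norms on the same balls shows that it is $O^*(\phi^\nu)$ for all $\nu<1$.

Put $\kappa_0=\frac12\sqrt{1+\lambda^2}$.

**Proposition 7.** *On $\mathbb C\times(0,\infty)$ with $\varrho=1$, let $D=\lambda\partial_z+\kappa_0\sum z^{k_j}f_j$. There is a unique $G$-metric $H^k$ with $\Omega(H^k)=0$ such that $d(H^k,e^{2u})$ is bounded and tends to zero at each point of $\mathbb C^*\times\{0\}$.*

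*Write $H^k=e^u\sigma_k^2e^u$, and let $a^k$ be the coefficients in the unitary frame given by $\sigma_ke^u$. Then $a^k$ is homogeneous of degree $-1$. For every $\nu\in(0,1)$,*
$$\sigma_k=1+O^*\big((y/R)^\nu\big),\qquad a^k=\big(0,\ \kappa_0\hat f/y,\ -h/(2y)\big)+O^*\big(y^{-1}(y/R)^\nu\big). \tag{12}$$
*On the axis $z=0$ we have $y\chi=-(\mu+h/2)$.*

*Proof.* Exhaust the half-space by compact smooth domains. On each, solve the Dirichlet problem with boundary value $e^{2u}$. By Lemmas 1 and 6 and (11), these solutions satisfy $d(H,e^{2u})\le C_\nu(y/R)^\nu$. Lemma 2 gives a convergent subsequence, and the rescaling remark gives (12). Uniqueness follows from Lemma 1 and Phragmén–Lindelöf.

For $\zeta\in\mathbb C^*$, pull back by $(z,y)\mapsto(\zeta z,|\zeta|y)$ and change frame by $\zeta^{\mu+h/2}$. This preserves $D$, the metric $e^{2u}$ and the equation. By uniqueness it preserves $H^k$.

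Taking $\zeta>0$ shows that $\sigma_k$ is homogeneous of degree zero. Taking $|\zeta|=1$ shows that its constant value on the axis commutes with $\mu+h/2$. Hence $a_3^k=-u_y=-(\mu+h/2)/y$ on the axis. ∎

Two consequences concern condition (2).

First, (2) implies (B1) and (B2) near $p$. Condition (B2) is immediate from (12). For (B1), change frame locally by the unitary element $(z/r)^\mu$. This turns $\hat f$ into $f+O(y^2/R^2)$ and adds $O(1/r)$ to $a$. So (B1) holds with $m=1$.

Second, (2) can hold for at most one $k$. Indeed, it implies that the conjugacy class of $-y\chi(p,y)$ tends to that of the dominant element $\mu+h/2$.

## 5. Existence and boundary behaviour

Fix a semistable $\lambda$-oper with singularities in $S$.

### 5.1 A reference metric

Choose a smooth $T$-reduction of $P_B$. One exists because $B/T$ is contractible. In its frames,
$$D_1=\partial_{\bar z}+b_1,\qquad D_2=\lambda\partial_z+\sum\varphi_jf_j+b_2,\qquad b_i\in\mathfrak b.$$
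Choose smooth functions $k_j$ on $\Sigma$ that equal the constants $k_j(p)$ near each $p\in S$. Define
$$H_0=e^{2u},\qquad u=u^*\in\operatorname{Lie}T,\qquad e^{\alpha_j(u)}=y\,\kappa^{-1}|\varphi_j|\,(R/r)^{k_j}.$$
This $G$-metric is independent of the coordinate and of the $T$-frame.

Near $p\in S$, choose the frame so that $\varphi_j=\kappa z^{k_j}$. Then (9) and (10) hold. In particular, $H_0$ is smooth for $y>0$.

Away from $S$, choose the frame so that $\varphi_j=\kappa$. Then $u-\frac h2\log y$ is smooth up to $y=0$ and is $O(y^2)$. So $a=a^{\rm NP}+O^*(1)$ and $\Omega(H_0)=O(1/y)$ there. Together with Lemma 6, this gives $|\Omega(H_0)|\le C/(yR)$ on $\Sigma\times(0,1]$.

For large $y$, take a Jordan–Hölder filtration $0=W_0\subset W_1\subset\cdots$ of $(E,D)$. Give its stable degree-zero factors $E_l=W_l/W_{l-1}$ harmonic metrics $J_l$. The metric $J_{\rm gr}=\bigoplus J_l$ has constant determinant, which we normalise to one. Split the filtration smoothly, and for $y\ge2$ put
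$$H^\flat=\bigoplus_ly^{4(l-l_0)}J_l,\qquad\text{where }\sum_l(l-l_0)\operatorname{rk}E_l=0 .$$
In $H^\flat$-unitary frames, the extension terms of $D_1,D_2$ and their derivatives along $\Sigma$ are $O(y^{-2})$. Also $a_3=-2(l-l_0)/y$ on $E_l$. Hence $\Omega(H^\flat)=O(y^{-2})$.

Extend $H^\flat$ smoothly, with determinant one, so that it equals $H_0$ for $y\le1$. It need not be a $G$-metric, since we use it for comparison.

### 5.2 The solution

For each $\nu\in(0,1)$ there is a function $v\ge0$ with
$$-\Delta v\ge2|\Omega(H^\flat)|,\qquad v\le C(y/R)^\nu\ \ (y\le1),\qquad v\le C\log(1+y)\ \ (y\ge1). \tag{13}$$
To construct it, let $v_1$ be $(y/R)^\nu$ cut off between $y=1$ and $y=2$.

Near a knot, $\varrho^{-2}=1+O(r)$ changes (11) by $O(ry^\nu R^{-\nu-2})$. The second term of (11) absorbs this. Away from the knots, $-\Delta v_1=\nu(1-\nu)y^{\nu-2}R^{-\nu}+O(1)$. So $-\Delta v_1\ge\nu(1-\nu)/(yR)-C$ for $y\le2$. Now take $v=C_1v_1+C_2\log(1+y)$ with $1\ll C_1\ll C_2$.

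Let $\bar H$ be a $G$-metric that equals $H_0$ for $y\le1$ and is independent of $y$ for $y\ge2$. By Lemma 3, there is a $G$-metric $H_n$ solving the equation on $\Sigma\times[1/n,n]$ with boundary value $\bar H$. The distance $d(H_n,H^\flat)$ is zero at $y=1/n$ and is $O(\log n)$ at $y=n$. Lemma 1 and (13) give
$$d(H_n,H^\flat)\le v+C\,\frac{\log n}{n}\,y .$$
By Lemma 2, a subsequence converges to a $G$-metric $H$ with
$$\Omega(H)=0,\qquad d(H,H^\flat)\le v\quad\text{for each choice of }\nu. \tag{14}$$

For $y\le1$ write $H=e^u\sigma^2e^u$. The rescaling remark gives $\sigma=1+O^*((y/R)^\nu)$ for all $\nu<1$. In particular, $a=a^{\rm NP}+O(y^{\nu-1})$ outside any fixed neighbourhood of $S$.

### 5.3 Convergence to the model

Near $p\in S$, let $k=k(p)$ and use the frame (10). Put $H'=e^u\sigma_k^2e^u$ and $X=y^{-1}\operatorname{Ad}(\sigma_k)\hat f$. By (12) we can write $a^k=(Y_1,\ \kappa_0X+Y_2,\ a_3^k)$, where
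$$Y_i=O^*\big(y^{-1}(y/R)^\nu\big),\qquad \partial_zX,\ \partial_{\bar z}X=O\big(y^{-2}(y/R)^\nu\big).$$
The coefficients of the actual operators, in the $H'$-unitary frame, are
$$(Y_1,\ \kappa X+Y_2,\ a_3^k)+O^*(1). \tag{15}$$

Insert (15) into (1). The $O^*(1)$ terms and the derivatives of $\kappa$ contribute $O(1/y)$. What remains has the form $A_0+\kappa^{-1}A_1+\kappa^{-2}A_2$. Here the $A_i$ do not depend on $\kappa$, and $A_1,A_2=O(y^{-2}(y/R)^\nu)$. This expression vanishes at $\kappa=\kappa_0$, because $a^k$ is a solution. Since $\kappa-\kappa_0=O(r)$, we conclude that
$$|\Omega(H')|\le Cy^{\nu-2}.$$

Work on a small half-ball $R\le R_0$, where $d(H,H')\le C(y/R)^\nu$. For large $C'$, the function $d(H,H')-C'y^\nu$ is bounded and subharmonic. Its boundary values are at most zero except possibly at $(p,0)$. The function $R^{-1/2}$ is superharmonic if $R_0$ is small. Subtract $tR^{-1/2}$, apply the maximum principle, and let $t\downarrow0$. This gives $d(H,H')\le C'y^\nu$.

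By the rescaling remark, $\sigma-\sigma_k=O^*(y^\nu)$ for all $\nu<1$. So the coefficients of $H$ differ from (15) by $O(y^{\nu-1})$. Finally, $\kappa=\varrho\kappa_0$ and $(\varrho-1)Y_2=O(y^{\nu-1})$. This proves (2) for every $\epsilon<1$. In particular, $H$ satisfies (B1) and (B2).

Since $d(H,H_0)$ is bounded near $y=0$, the $B$-reduction defined by $H$ in Proposition 4 is the given one.

## 6. Behaviour at infinity

It remains to prove (B3) and part (c) for $H$. Estimate (14) allows logarithmic growth, so it does not give these directly.

For $t\ge0$, the function $d(H(y+t),H(y))$ is subharmonic and is $O(\log y)$ at infinity. The half-cylinder principle and (14) give
$$d(H(y+t),H(y))\le\max_\Sigma d(H(1+t),H(1))\le C\log(1+t)\qquad(y\ge1). \tag{16}$$
In particular, $\chi$ is bounded for $y\ge1$.

For a metric $J$ on $E\to\Sigma$, define
$$\delta(J)=\inf_\iota\ \sum_{i=1,2}\ \sup_\Sigma\ \kappa^{-1}\big|\iota D_i\iota^{-1}-D_i^{\rm gr}\big| .$$
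Here $\iota$ ranges over smooth isometries $(E,J)\to(\operatorname{Gr}E,J_{\rm gr})$, and $D_i^{\rm gr}$ are the operators of $\operatorname{Gr}E$. Composing $\iota$ with $(J^{-1}J')^{1/2}$ shows that $\delta$ is continuous in the $C^1$ topology. By construction, $\delta(H^\flat(y))=O(y^{-2})$.

**Lemma 8.** *Let $I\ni0$ be an open interval. Let $H_n$ be solutions for $(E,D)$ on $\Sigma\times I$, with uniformly bounded $\chi$. Suppose that $d(H_n(0),J'_n)\le C$ for metrics $J'_n$ with $\delta(J'_n)\le1$.*

*Then a subsequence converges in $C^\infty_{\rm loc}$, modulo unitary gauge transformations. If the limit has $\chi=0$, it is the harmonic bundle $(\operatorname{Gr}E,J_{\rm gr})$. In that case $\delta(H_n(0))\to0$ along the subsequence.*

*Proof.* There are $J_n'$-unitary frames on a fixed cover in which $a_1$ and $a_2$ are uniformly bounded. On discs of a fixed small radius, solve $\partial_{\bar z}\Psi_n+a_1\Psi_n=0$ by iterating the Cauchy transform. This gives holomorphic frames with $|\Psi_n-1|\le\frac12$ and with $\Psi_n$ bounded in $W^{1,4}$. Normalise them to have determinant one in $\det E$.

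In these frames the transition functions are bounded, and $\Phi_n$ is bounded in $L^4$ by (4). Both are holomorphic, so they subconverge smoothly on slightly smaller discs. The limits define a bundle with $\lambda$-connection $E_\infty$.

The matrices $H_n^{\pm1}$ are locally bounded, since $\chi$ is bounded. By Lemma 2 they also subconverge smoothly. A partition of unity gives smooth isomorphisms $E\to E_\infty$ that tend to the identity in these frames. Their unitary parts are the required gauge transformations.

Suppose the limit has $\chi=0$. Its metric is then harmonic, so $E_\infty$ is polystable. Scale the inclusions $E_1\to E$ to have supremum norm one with respect to $H_n(0)$. By Montel's theorem they subconverge to a nonzero morphism $E_1\to E_\infty$. This morphism is a subbundle inclusion, since $E_1$ is stable and $E_\infty$ is semistable, both of degree zero.

The quotients $E/E_1$ then converge, in suitable frames, to the semistable quotient $E_\infty/E_1$. Repeating the argument shows that $E_\infty$ has Jordan–Hölder factors $E_l$. Hence $E_\infty\cong\operatorname{Gr}E$. Uniqueness of harmonic metrics finishes the proof. ∎

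**An auxiliary solution with $\delta<1$.** Fix $Y\ge2$. Apply Lemma 3 for the group $SL_N$ on $\Sigma\times[Y,n]$, with boundary value $H^\flat$. Use the barrier $C\log(y/Y)$ and let $n\to\infty$. We obtain a solution $H_Y$ on $y>Y$, continuous up to $y=Y$, with
$$d(H_Y,H^\flat)\le C\log(y/Y).$$
The constant is independent of $Y$. It follows that $d(H_Y(Y+t),H_Y(Y))\le Ct/Y$. The argument for (16) then shows that $H_Y$ has $|\chi|\le C/Y$ everywhere.

Apply Lemma 8 on intervals of length two centred at $Y+1$, comparing with $H^\flat(Y+1)$. It shows that $\delta(H_Y(Y+1))\to0$ as $Y\to\infty$.

Suppose that for arbitrarily large $Y$ there were a height $y_Y>Y+1$ with $\delta(H_Y(y_Y))=1$. Apply Lemma 8 centred at $y_Y$, comparing with $H_Y(y_Y)$ itself. It would give $\delta(H_Y(y_Y))\to0$ along a subsequence, a contradiction. By continuity of $\delta$, we can therefore fix $Y$ such that
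$$\delta(H_Y(y))<1\qquad\text{for all }y\ge Y+1 .$$

**Convergence of $H$.** The function $d(H,H_Y)$ is subharmonic and $O(\log y)$. By the half-cylinder principle it is bounded. So Lemma 8 applies to the translates $H(y_n+\cdot)$ for any sequence $y_n\to\infty$. A diagonal subsequence converges to a solution $H_\infty$ on $\Sigma\times\mathbb R$, which satisfies (16) for all $y$.

Fix $t>0$ and put $q=H_\infty(y)^{-1}H_\infty(y+t)$. By Lemma 1, the function $\int_\Sigma\operatorname{tr}q$ is convex on $\mathbb R$. It is bounded, so it is constant. Assertion 2 of Lemma 1 then gives $\partial_yq=0$. Hence $H_\infty(nt)=H_\infty(0)q^n$, and
$$n\,d(H_\infty(t),H_\infty(0))=d(H_\infty(nt),H_\infty(0))\le C\log(1+nt).$$
Letting $n\to\infty$ shows that $H_\infty$ is independent of $y$, so it has $\chi=0$. By Lemma 8 it is $(\operatorname{Gr}E,J_{\rm gr})$. The sequence $y_n$ was arbitrary. This proves (B3) and the first statement of (c).

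Suppose now that $E$ is polystable, with harmonic metric $J$. The half-cylinder principle bounds $d(H,J)$ for $y\ge1$. By Lemma 2 and (B3), some sequence $H(y_n)$ converges on the fixed bundle to a harmonic $G$-metric $J_\infty$. By the half-cylinder principle, $\max_\Sigma d(H(y),J_\infty)$ is nonincreasing. So it tends to zero, and Lemma 2 makes the convergence smooth.

**Proof of the Main Theorem.** Proposition 4 defines the map in (a), and Proposition 5 shows that it is injective. Sections 5 and 6 construct an admissible solution for every semistable oper, so it is surjective. The constructed solutions satisfy (2) and (c). By injectivity, every admissible solution is one of them. Uniqueness of the charge was shown at the end of §4. ∎

The convergence in (c) need not be exponential. On a flat torus with $\lambda=0$, the Nahm pole itself is an admissible solution. Its Higgs bundle $(\mathcal O^N,\kappa f\,dz)$ is semistable but not polystable, and $\chi=-h/(2y)$.

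## 7. Counting solutions on the sphere

On $\mathbb{CP}^1$ every flat bundle is trivial, so the following count depends on allowing reducible limits. Let $V_k$ be the irreducible $SL_N$-module with Dynkin labels $k$.

**Corollary.** *Let $G=SL_N$, $\lambda\ne0$ and $\Sigma=\mathbb{CP}^1$, with any conformal metric. The number of gauge classes of admissible solutions with charges $k(p)$, $p\in S$, is at most*
$$\dim\Big(\bigotimes_{p\in S}V_{k(p)}\Big)^{SL_N}.$$
*Equality holds if $S$ lies on a circle or is generic. For $SU(2)$ with $2m$ such knots of charge one, the number is the Catalan number $\frac1{m+1}\binom{2m}{m}$.*

*Proof.* In a global flat frame, an oper is the osculating flag of a nondegenerate holomorphic curve $\mathbb{CP}^1\to\mathbb{CP}^{N-1}$. So isomorphism classes of opers are base-point-free $N$-dimensional subspaces of $H^0(\mathcal O(n))$, for some $n$.

The vanishing orders $0=o_1<\dots<o_N$ of such a subspace at $p$ satisfy $o_{j+1}-o_j=k_j(p)+1$. The Plücker formula
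$$\sum_{p}\sum_j(o_j-j+1)=N(n+1-N)$$
determines $n$. If it has no integer solution, both sides of the claimed count are zero.

Otherwise, these subspaces are exactly the points of the intersection of the corresponding Schubert varieties, taken with respect to the osculating flags at $S$. Indeed, the Plücker formula excludes any further ramification or base point.

This intersection is finite [EH]. By Schubert calculus, its length is the stated dimension. Mukhin, Tarasov and Varchenko [MTV] proved that it is reduced when the points are real. It is therefore reduced for points on any circle, and for generic points. Now apply the Main Theorem. ∎

## References

[DDX] P. Dimakis, D. Dinh, S. Xu, *Lagrangian correspondences for moduli spaces of Higgs bundles and holomorphic connections*, arXiv:2604.14127.

[Di1] P. Dimakis, *Model knot solutions for the twisted Bogomolny equations*, arXiv:2204.06617.

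[Di2] P. Dimakis, *The moduli space of solutions to the extended Bogomolny equations on $\Sigma\times\mathbb R_+$*, arXiv:2401.10999.

[Do] S. K. Donaldson, *Boundary value problems for Yang–Mills fields*, J. Geom. Phys. 8 (1992).

[EH] D. Eisenbud, J. Harris, *Divisors on general curves and cuspidal rational curves*, Invent. Math. 74 (1983).

[GW] D. Gaiotto, E. Witten, *Knot invariants from four-dimensional gauge theory*, Adv. Theor. Math. Phys. 16 (2012).

[HM1] S. He, R. Mazzeo, *The extended Bogomolny equations and generalized Nahm pole boundary condition*, arXiv:1710.10645.

[HM2] S. He, R. Mazzeo, *The extended Bogomolny equations with generalized Nahm pole boundary conditions, II*, Duke Math. J. 169 (2020); arXiv:1806.06314.

[HM3] S. He, R. Mazzeo, *Opers and the twisted Bogomolny equations*, arXiv:1902.11183.

[Mi] V. Mikhaylov, *On the solutions of generalized Bogomolny equations*, JHEP 2012, no. 5, 112.

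[Mo] T. Mochizuki, *Kobayashi–Hitchin correspondence for tame harmonic bundles II*, Geom. Topol. 13 (2009); arXiv:math/0602266.

[MTV] E. Mukhin, V. Tarasov, A. Varchenko, *Schubert calculus and representations of the general linear group*, J. Amer. Math. Soc. 22 (2009).

[NR] L. Ni, H. Ren, *Hermitian–Einstein metrics for vector bundles on complete Kähler manifolds*, Trans. Amer. Math. Soc. 353 (2001).

[Si] C. Simpson, *Constructing variations of Hodge structure using Yang–Mills theory and applications to uniformization*, J. Amer. Math. Soc. 1 (1988).

[W] E. Witten, *Fivebranes and knots*, Quantum Topol. 3 (2012).
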